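# Estimates for the Kähler–Einstein metric and positivity of the spectrum on Lipschitz pseudoconvex domains in $\mathbb C^n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Omega$ be a bounded pseudoconvex domain in $\mathbb C^n$ with Lipschitz boundary. We prove that its complete Kähler–Einstein metric satisfies a linear isoperimetric inequality, so the bottom of the spectrum of the Laplacian is positive. The proof rests on a pointwise estimate for the decay of the volume form in a direction transversal to the boundary.

The result does not follow from Kähler hyperbolicity. For every $n\ge3$ we construct a pseudoconvex domain with $C^\infty$ boundary whose Kähler–Einstein form has no bounded primitive. We also find the sharp lower bound for the spectrum on complete Hartogs domains.

## Introduction

Every bounded pseudoconvex domain $\Omega\subset\mathbb C^n$ carries a unique complete Kähler metric $\omega$ with $\mathrm{Ric}(\omega)=-\omega$ (Cheng–Yau [CY], Mok–Yau [MY]). We write $dV$ for its volume form and $|\cdot|_\omega$ for its norms, and we assume $n\ge2$. Our principal result is the following.

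**Theorem 1.** *Let $\Omega\subset\mathbb C^n$ be a bounded pseudoconvex domain with Lipschitz boundary. There is a constant $C$ such that*
$$\int_\Omega|f|\,dV\le C\int_\Omega|\partial f|_\omega\,dV\tag{0.1}$$
*for all real $f\in C_0^\infty(\Omega)$. In particular, the bottom of the spectrum*
$$\lambda_0(\Omega)=4(n+1)\inf_{f}\frac{\int_\Omega|\partial f|_\omega^2\,dV}{\int_\Omega f^2\,dV}\tag{0.2}$$
*is positive.*

The factor in (0.2) is the usual one, for which the ball has $\lambda_0=n^2$. Munteanu [Mu] proved that $\lambda_0\le n^2$ always holds.

The known lower bounds go back to Donnelly–Fefferman [DF] and Gromov [Gr]. The metric is called *Kähler hyperbolic* if
$$\omega=d\theta\quad\text{with}\quad\sup_\Omega|\theta|_\omega<\infty.\tag{0.3}$$
In that case $\omega^n=d(\theta\wedge\omega^{n-1})$, and (0.1) follows from Stokes' theorem. Condition (0.3) holds on smooth strongly pseudoconvex domains by the boundary asymptotics of [CY]. Yeung [Ye] proved it for domains with the uniform squeezing property, which include all bounded convex domains [KZ]. For the Bergman metric, Donnelly [Do] verified it on several classes of weakly pseudoconvex domains. Sufficient conditions for $\lambda_0=n^2$ were given by Li–Tran [LT] and Li–Wang [LW].

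A smooth weakly pseudoconvex domain need not have the uniform squeezing property [FR], and no general bound for the sectional curvature of $\omega$ is available on such a domain. To our knowledge, both (0.3) and the positivity of $\lambda_0$ were open for general pseudoconvex domains, even with $C^\infty$ boundary. Theorem 1 settles the second question, and Theorem 3 below answers the first in the negative.

We write $\omega=i\partial\bar\partial u$, where
$$\det(u_{j\bar k})=e^u,\qquad dV=e^u\,d\lambda,\tag{0.4}$$
and $d\lambda$ is Lebesgue measure. Let $\nu$ be a constant vector pointing into $\Omega$, and put $u_{\nu\bar\nu}=|\nu|_\omega^2$. By integration along real lines parallel to $\nu$, the proof of Theorem 1 reduces to the inequality
$$\int_0^{s_0}e^{u(x+s\nu)}\,ds\le C\,\frac{e^{u(x)}}{|\nu|_\omega(x)}.\tag{0.5}$$
Thus the volume form must decay inward at least at the rate set by the length of $\nu$. We prove this under a condition involving only one complex direction.

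**Definition 0.1.** A domain $\Omega$ satisfies the *sector condition* at $p\in b\Omega$ if there are a Euclidean unit vector $\nu$ and numbers $r,s_0>0$ and $0<\kappa<1$ such that
$$x+(s+\kappa s\zeta)\nu\in\Omega\quad\text{for all }x\in\overline\Omega\cap\overline{B(p,r)},\ \ 0<s\le s_0,\ \ \zeta\in\mathbb C,\ |\zeta|\le1.\tag{0.6}$$

A Lipschitz domain satisfies this condition at every boundary point. Our proof of Theorem 1 uses no other regularity of $b\Omega$.

**Theorem 2.** *Let $\Omega\subset\mathbb C^n$ be a bounded pseudoconvex domain satisfying (0.6) at $p$. There is a constant $C$ such that*
$$e^{u(x+s\nu)}\le\frac{C\,e^{u(x)}}{1+s^2u_{\nu\bar\nu}(x)}\tag{0.7}$$
*for all $x\in\Omega\cap B(p,r/2)$ and $0<s\le s_0$.*

Integration in $s$ gives (0.5). We prove Theorem 2 by comparing $u$ with an average of its translates. The term $\log u_{\nu\bar\nu}$ enters the maximum principle as in the classical second order estimates of Pogorelov, Aubin and Yau (cf. [Y3]). Since the comparison function is built from $u$ itself, no model metric near $b\Omega$ is needed.

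The next theorem shows that Theorem 1 cannot be obtained from (0.3).

**Theorem 3.** *For every $n\ge3$ there is a bounded pseudoconvex complete Reinhardt domain in $\mathbb C^n$ with $C^\infty$ boundary whose Kähler–Einstein metric is not Kähler hyperbolic.*

In view of [LT] and [LW], one may ask whether $\lambda_0=n^2$ for all strongly pseudoconvex domains in $\mathbb C^n$, or at least whether $\lambda_0$ has a lower bound depending only on $n$. Neither is true, but a sharp bound holds in the presence of a symmetry. Recall that $\Omega$ is a *complete Hartogs domain* if $(z',z_n)\in\Omega$ implies $(z',\tau z_n)\in\Omega$ for $|\tau|\le1$.

**Theorem 4.** (1) *Every bounded pseudoconvex complete Hartogs domain satisfies $\lambda_0\ge(n+1)/2$. The constant is sharp, even among smooth strongly pseudoconvex complete Hartogs domains.*

(2) *For every $\epsilon>0$ there is a smooth bounded strongly pseudoconvex domain with $\lambda_0<\epsilon$, and a smooth bounded strongly convex domain with $\lambda_0<n(n+1)/2+\epsilon$.*

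We do not know whether (0.3) holds on all smooth bounded pseudoconvex domains in $\mathbb C^2$, or whether Theorem 1 extends to domains with merely continuous boundary.

Section 1 collects the consequences of the maximum principle that we need. Theorem 2 is proved in Section 2. Section 3 treats Hartogs domains and proves Theorem 4, and Section 4 contains the example for Theorem 3. Theorem 1 is proved in Section 5.

## 1. The maximum principle and preliminaries for Theorems 1–4

For a Kähler metric $\omega=i\sum g_{j\bar k}dz_j\wedge d\bar z_k$ we put
$$\Delta=\sum g^{j\bar k}\partial_j\partial_{\bar k},\qquad|\partial f|_\omega^2=\sum g^{j\bar k}f_jf_{\bar k}\quad(f\text{ real}).$$
In particular, $\Delta u=n$ in (0.4). The letters $c$ and $C$ denote positive constants that may change from line to line. A *Kähler–Einstein metric* always means one with $\mathrm{Ric}(\omega)=-\omega$.

We use three published results.

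**(A)** ([CY], [MY]) On a bounded pseudoconvex domain, the function $u$ in (0.4) is smooth and $u(x)\to+\infty$ as $x\to b\Omega$.

**(B)** (The Omori–Yau maximum principle, [Y1]) Let $M$ be complete with Ricci curvature bounded below, and let $h\in C^2(M)$ be bounded below. Then there are points $x_k$ with $h(x_k)\to\inf h$, $|\partial h|_\omega(x_k)\to0$ and $\liminf\Delta h(x_k)\ge0$.

**(C)** (Yau's Schwarz lemma, [Y2]) Let $\Psi$ be a holomorphic map from a complete Kähler–Einstein manifold $(M,\omega)$ to a ball or to a hyperbolic plane domain, with its complete Kähler–Einstein metric $\omega'$. Then $\Psi^*\omega'\le C\omega$, where $C$ depends only on the dimensions.

Applying (C) to the inclusion of a bounded pseudoconvex domain $\Omega$ in a large ball, we get $\omega\ge c\,i\partial\bar\partial|z|^2$. Hence
$$|\partial\chi|_\omega^2+|\Delta\chi|\le C_\chi\quad\text{on }\Omega\text{ for every real }\chi\in C_0^\infty(\mathbb C^n).\tag{1.1}$$
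The eigenvalues of $(u_{j\bar k})$ are bounded below and their product is $e^u$. So for every Euclidean unit vector $\nu$,
$$e^u\ge c,\qquad|\nu|_\omega\le Ce^{u/2}\le C'e^u.\tag{1.2}$$

The following form of (B) is standard. We include the proof because the function is not assumed to be bounded.

**Lemma 1.1.** *Let $M$ be a complete Kähler–Einstein manifold and let $a,c,C>0$. Suppose that $f\ge0$ is smooth on $M$ and that*
$$\Delta\log f\ge cf^a-C\quad\text{at every point where }cf^a>C.$$
*Then $cf^a\le C$ on $M$.*

*Proof.* Suppose not. Put $b=a/2$ and $h=(1+f)^{-b}$. Then
$$h\Delta h=\frac{b+1}b|\partial h|_\omega^2-\frac{b\,h^2}{1+f}\Delta f.$$
Choose points $x_k$ for $h$ as in (B), so that $f(x_k)\to\sup f$. For large $k$ we have $\Delta f\ge f\Delta\log f\ge f(cf^a-C)$ at $x_k$. Since $0<h\le1$, it follows that
$$\limsup_k\ \frac{f\,(cf^a-C)}{(1+f)^{1+a}}(x_k)\le0.$$
But this quotient has a positive limit, whether $\sup f$ is finite or infinite. $\square$

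Let $\Psi:(M,\omega)\to(M',\omega')$ be a holomorphic map between Kähler–Einstein manifolds of dimension $n$, and put $q=\Psi^*\omega'^n/\omega^n$. Where $q>0$, the Einstein equations and the arithmetic–geometric mean inequality give
$$\Delta\log q=\mathrm{tr}_\omega\Psi^*\omega'-n\ge nq^{1/n}-n.\tag{1.3}$$
Lemma 1.1 therefore yields the Schwarz lemma for volume forms (cf. [Y2], [MY]).

**Proposition 1.2.** *If $M$ is complete, then $\Psi^*\omega'^n\le\omega^n$.*

In particular, $u$ is invariant under every unitary map that preserves $\Omega$.

Finally, a holomorphic vector field $X$ on a Kähler–Einstein manifold satisfies the Bochner formula $\Delta|X|_\omega^2=|\nabla X|_\omega^2+|X|_\omega^2$. Since $\big|\partial|X|_\omega^2\big|_\omega\le|\nabla X|_\omega|X|_\omega$, we have
$$\Delta\log|X|_\omega^2\ge1\quad\text{where }X\ne0.\tag{1.4}$$

## 2. Decay of the volume form along transversal directions

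In this section we prove Theorem 2. Let $B=B(p,r)$ and fix $0<s\le s_0$. All constants will be independent of $s$.

On the unit disc $\mathbb D$ consider the probability density
$$\vartheta(\zeta)=\frac3\pi(1-|\zeta|^2)^2,\qquad\vartheta_{\zeta\bar\zeta}=\frac3\pi(4|\zeta|^2-2).$$
For $x\in\Omega\cap B$ we define
$$v(x)=\int_{\mathbb D}u\big(x+(s+\kappa s\zeta)\nu\big)\,\vartheta(\zeta)\,d\lambda(\zeta).\tag{2.1}$$
By (0.6), $v$ is smooth and strictly plurisubharmonic on $\Omega\cap B$. Since $\vartheta$ is radial and $u$ is plurisubharmonic,
$$v(x)\ge u(x+s\nu).\tag{2.2}$$

We have no a priori bound for the oscillation of $u$ on the disc in (2.1). We measure it by
$$w_x(\zeta)=u\big(x+(s+\kappa s\zeta)\nu\big)-v(x),\qquad G(x)=\int_{\mathbb D}e^{w_x/n}\,\vartheta\,d\lambda.$$
Since $\int w_x\vartheta\,d\lambda=0$, Jensen's inequality gives $G\ge1$. The next lemma shows that a large oscillation increases the determinant of $v$ at least as much as it increases $v_{\nu\bar\nu}$.

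**Lemma 2.1.** *On $\Omega\cap B$ we have*
$$\det(v_{j\bar k})\ge e^vG^n\quad\text{and}\quad s^2v_{\nu\bar\nu}\le CG,\tag{2.3}$$
*where $C$ depends only on $n$ and $\kappa$.*

*Proof.* The function $\det^{1/n}$ is concave on positive Hermitian matrices. By (0.4),
$$\det(v_{j\bar k})^{1/n}(x)\ge\int_{\mathbb D}e^{u(x+(s+\kappa s\zeta)\nu)/n}\,\vartheta\,d\lambda=e^{v(x)/n}G(x).$$
This is the first inequality.

Write $w=w_x$ and let $w^\pm$ be its positive and negative parts. Both $\vartheta$ and its gradient vanish on $b\mathbb D$, and $\vartheta_{\zeta\bar\zeta}$ is negative only where $|\zeta|^2<1/2$. Hence
$$(\kappa s)^2v_{\nu\bar\nu}(x)=\int_{\mathbb D}w_{\zeta\bar\zeta}\,\vartheta\,d\lambda=\int_{\mathbb D}w\,\vartheta_{\zeta\bar\zeta}\,d\lambda\le C\int_{\mathbb D}w^+d\lambda+C\int_{|\zeta|^2<1/2}w^-d\lambda.\tag{2.4}$$
For the first term on the right we use
$$\frac wn=\log\big(e^{w/n}\vartheta\big)-\log\vartheta\le e^{w/n}\vartheta+|\log\vartheta|.$$
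Since $\log\vartheta$ is integrable, $\int w^+d\lambda\le C(G+1)\le2CG$. For the second term, $\vartheta\ge c$ on $\{|\zeta|^2<1/2\}$, and
$$\int_{\mathbb D}w^-\vartheta\,d\lambda=\int_{\mathbb D}w^+\vartheta\,d\lambda\le nG.$$
Substitution in (2.4) proves the lemma. $\square$

**Proposition 2.2.** *The function*
$$F=v-u+\log\big(1+s^2u_{\nu\bar\nu}\big)$$
*satisfies $\Delta F\ge c\,e^{F/n}-C$ on $\Omega\cap B$, with constants depending only on $n$ and $\kappa$.*

*Proof.* At a given point choose an $\omega$-orthonormal basis whose first vector is proportional to $\nu$. In this basis the complex Hessian of $v$ is a positive Hermitian matrix with trace $\Delta v$ and first diagonal entry $v_{\nu\bar\nu}/u_{\nu\bar\nu}$. Its determinant is $e^{-u}\det(v_{j\bar k})$. By Hadamard's inequality,
$$e^{-u}\det(v_{j\bar k})\le(\Delta v)^n,\qquad e^{-u}\det(v_{j\bar k})\le\frac{v_{\nu\bar\nu}}{u_{\nu\bar\nu}}(\Delta v)^{n-1}.$$
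Multiply the second inequality by $s^2u_{\nu\bar\nu}$, add the first, and apply Lemma 2.1. This gives
$$e^FG^n\le(\Delta v)^n+CG(\Delta v)^{n-1}\le CG\,(1+\Delta v)^n.$$
Since $G\ge1$, we conclude that
$$\Delta v\ge c\,e^{F/n}-1.\tag{2.5}$$

By (1.4), applied to the constant vector field $\nu$, we have $\Delta\log u_{\nu\bar\nu}\ge0$. The function $\log(1+s^2u_{\nu\bar\nu})$ is an increasing convex function of $\log u_{\nu\bar\nu}$, so its Laplacian is also nonnegative. Thus $\Delta F\ge\Delta v-n$, and (2.5) completes the proof. $\square$

*Proof of Theorem 2.* Choose $\chi\in C_0^\infty(B)$ with $0\le\chi\le1$ and $\chi=1$ on $B(p,r/2)$. The function $f=\chi^{2n}e^F$, extended by zero, is smooth on $\Omega$. By (1.1), $\Delta\log\chi\ge-C\chi^{-2}$ where $\chi>0$. Proposition 2.2 then gives
$$\Delta\log f\ge c\,e^{F/n}-C\chi^{-2}=\chi^{-2}\big(cf^{1/n}-C\big)\quad\text{where }f>0.\tag{2.6}$$
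Since $\chi^{-2}\ge1$, Lemma 1.1 applies and bounds $f$ independently of $s$. Hence $F\le C$ on $\Omega\cap B(p,r/2)$. Together with (2.2), this is (0.7). $\square$

**Corollary 2.3.** *For $x\in\Omega\cap B(p,r/2)$ let $m(x)=\int_0^{s_0}e^{u(x+s\nu)}ds$. Then*
$$m(x)\,|\nu|_\omega(x)\le Ce^{u(x)},\tag{2.7}$$
*and*
$$m(x)\,e^{-u(x)}\to0\quad\text{uniformly as }x\to b\Omega.\tag{2.8}$$

*Proof.* Inequality (2.7) follows from (0.7) and the identity $\int_0^\infty(1+s^2a^2)^{-1}ds=\pi/(2a)$.

Let $0<\epsilon<s_0$. By (0.7), the integral over $0<s<\epsilon$ is at most $C\epsilon e^{u(x)}$. By (0.6), the points $x+s\nu$ with $\epsilon\le s\le s_0$ lie in a compact subset of $\Omega$ that does not depend on $x$. Therefore $m\,e^{-u}\le C\epsilon+C_\epsilon e^{-u}$, and (2.8) follows from (A). $\square$

## 3. The bottom of the spectrum on Hartogs domains

When $\Omega$ has a circular symmetry, the translates used in Section 2 can be replaced by a derivative, and the constants become explicit.

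**Proposition 3.1.** *If $\Omega$ is a bounded pseudoconvex complete Hartogs domain, then $\lambda_0(\Omega)\ge(n+1)/2$.*

*Proof.* Let $X=z_n\,\partial/\partial z_n$ and $V=Xu+1$. The function $V$ is real because $u$ is invariant under rotations in $z_n$. Applying $X$ to the equation $\log\det(u_{j\bar k})=u$, we obtain $\Delta(Xu)-1=Xu$. Also $V_{\bar k}=z_nu_{n\bar k}$. Thus
$$\Delta V=V,\qquad|\partial V|_\omega^2=|X|_\omega^2.\tag{3.1}$$

By Proposition 1.2, $u(z',\tau z_n)+2\log\tau\le u(z)$ for $0<\tau\le1$. Differentiating at $\tau=1$ gives $V\ge0$. Since $V=1$ on $\{z_n=0\}$, the strong maximum principle shows that $V>0$.

Put $f=|X|_\omega^2/V^2$. By (3.1), $\Delta\log V=1-f$. By (1.4), $\Delta\log f\ge2f-1$ where $f>0$. Lemma 1.1 gives $f\le1/2$. It follows that $h=V^{-1/2}$ satisfies
$$\Delta h=\Big(-\frac12+\frac34f\Big)h\le-\frac18h.$$
For real $\varphi\in C_0^\infty(\Omega)$, integration by parts gives
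$$\int_\Omega|\partial\varphi|_\omega^2\,dV=\int_\Omega h^2|\partial(\varphi/h)|_\omega^2\,dV-\int_\Omega\frac{\Delta h}h\varphi^2\,dV\ge\frac18\int_\Omega\varphi^2\,dV.$$
The proposition follows from (0.2). $\square$

The upper bounds in Theorem 4 come from exhausting products of plane domains. On such a product we use the product Kähler–Einstein metric and define $\lambda_0$ by (0.2).

**Lemma 3.2.** *Let $\Omega_\infty$ be a product of $n$ hyperbolic plane domains. Suppose that it is the increasing union of bounded pseudoconvex domains $\Omega_j$. Then $\limsup\lambda_0(\Omega_j)\le\lambda_0(\Omega_\infty)$.*

*Proof.* Let $u_j,u_\infty$ be the solutions of (0.4), with metrics $\omega_j,\omega_\infty$. By Proposition 1.2, the functions $u_j$ decrease to a limit $u'\ge u_\infty$. Applying (C) to each coordinate, we get $\omega_j\ge c\,\omega_\infty$.

On each compact set, the determinants $e^{u_j}$ are uniformly bounded for large $j$. So the metrics $\omega_j$ are uniformly equivalent to the Euclidean metric there. The interior $C^{2,\alpha}$ estimate for the complex Monge–Ampère equation with bounded complex Hessian [W], followed by the Schauder estimates, shows that $u_j\to u'$ in $C^\infty_{\rm loc}$.

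Thus $i\partial\bar\partial u'$ is a Kähler–Einstein metric on $\Omega_\infty$. Since $\omega_\infty$ is complete, Proposition 1.2 gives $u'\le u_\infty$. Hence $\omega_j\to\omega_\infty$ locally smoothly, and the Rayleigh quotient of each fixed test function converges. $\square$

*Proof of Theorem 4.* Let $\Sigma=\mathbb C\setminus\{0,1\}$. The infimum of the quotient in (0.2) is $0$ for $\Sigma$, which is complete and has finite area, and it is $1/8$ for $\mathbb D$. This infimum is additive under products. Therefore
$$\lambda_0(\Sigma^n)=0,\qquad\lambda_0(\Sigma^{n-1}\times\mathbb D)=\frac{n+1}2,\qquad\lambda_0(\mathbb D^n)=\frac{n(n+1)}2.$$
Part (2) follows from Lemma 3.2. We exhaust $\Sigma^n$ by smooth strongly pseudoconvex domains and $\mathbb D^n$ by smooth strongly convex domains.

The inequality in part (1) is Proposition 3.1. For its sharpness, let $\phi\ge0$ be a smooth strictly plurisubharmonic exhaustion of $\Sigma^{n-1}$, and let $R_j\uparrow\infty$ be regular values of $\phi$. Let $\Omega_j$ be the component of
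$$\{\phi(z')/R_j+|z_n|^2<1\}$$
that contains a fixed point. These are smooth bounded strongly pseudoconvex complete Hartogs domains, and they exhaust $\Sigma^{n-1}\times\mathbb D$. Lemma 3.2 completes the proof. $\square$

## 4. A smooth pseudoconvex domain that is not Kähler hyperbolic

By Stokes' theorem, (0.3) bounds the area of every closed holomorphic disc in $\Omega$ by a constant times the length of its boundary. We construct discs of unbounded area whose boundaries have bounded length.

Let $n\ge3$ and $l=n-2$, and use coordinates $(x,y,w)\in\mathbb C\times\mathbb C\times\mathbb C^l$. For $k\ge1$ put
$$\xi_k=x/r_k,\qquad\eta_k=y/r_k,\qquad\phi_k=8^k\xi_k^k\,\eta_k,$$
$$G_k=\{(x,y):|\xi_k|<1,\ |\eta_k|<1,\ |\phi_k|<1\}.$$
Here $r_1=1$, and $r_{k+1}>0$ is chosen so small that $G_{k+1}\subset G_k$.

Fix a smooth convex function $h$ on $\mathbb R$ that vanishes on $(-\infty,1]$ and is positive on $(1,\infty)$. The function
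$$P_k=h(|\xi_k|^2)+h(|\eta_k|^2)+h(|\phi_k|^2)$$
is smooth and plurisubharmonic on $\mathbb C^2$, and it vanishes on $G_k$. We choose constants $c_k>0$ inductively, and put $a_k=\min\{1,c_kh(4)\}$. We take $c_j$ so small that the $C^j$ norm of $c_jP_j$ on $\{|x|,|y|\le j\}$ is at most $2^{-j}$, and that
$$c_jP_j\le2^{-j}a_k/100\quad\text{on }G_k\text{ for all }k<j.$$
Then $P=\sum c_kP_k$ is smooth and plurisubharmonic. Define
$$\Omega=\{(x,y,w):P(x,y)+|w|^2<1\}.\tag{4.1}$$

This is a bounded pseudoconvex complete Reinhardt domain. The radial derivative of $P$ is nonnegative, and it is positive where $P>0$. Hence the radial derivative of the defining function is positive on $b\Omega$, and $b\Omega$ is $C^\infty$.

On $G_k$ the terms $P_j$ with $j\le k$ vanish, so $P<a_k/100$ there. On the other hand, $P<a_k$ forces $|\xi_k|<2$ and $|\phi_k|<2$. Thus
$$G_k\times\{w:1-|w|^2>a_k/100\}\subset\Omega,\tag{4.2}$$
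$$\Omega\cap\{1-|w|^2<a_k\}\subset\{|\xi_k|<2,\ |\phi_k|<2\}.\tag{4.3}$$

Choose $w_k\in\mathbb C^l$ with $1-|w_k|^2=a_k/10$. We consider the holomorphic disc $\xi\mapsto(r_k\xi,0,w_k)$, $|\xi|<1$, which lies in $\Omega$ by (4.2).

**Proposition 4.1.** *There are real numbers $b_k$ and a constant $C$ independent of $k$ such that*
$$\big|u(r_k\xi,0,w_k)-2k\log|\xi|-b_k\big|\le C\quad\text{for }\ \tfrac38\le|\xi|\le\tfrac78.\tag{4.4}$$

*Proof.* The map $\Psi=(\xi_k,\phi_k,w)$ has Jacobian $J=8^kr_k^{-2}\xi_k^k$. It suffices to prove that
$$c\,|J|^2a_k^{-l-1}\le e^u\le C\,|J|^2a_k^{-l-1}\tag{4.5}$$
at the points in question, with constants independent of $k$.

We begin with the lower bound. Let $\mathbb B^l$ be the unit ball of $\mathbb C^l$, and let $\omega'$ be the complete Kähler–Einstein metric of $(2\mathbb D)^2\times\mathbb B^l$. Its volume density is at least $c\,(1-|w|^2)^{-l-1}$. By (4.3), the quotient $q=\Psi^*\omega'^n/\omega^n$ is defined on $\Omega\cap\{1-|w|^2<a_k\}$, and it satisfies (1.3) there.

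Let $t=-\log(1-|w|^2)$. On $\mathbb B^l$ we have $i\partial t\wedge\bar\partial t\le i\partial\bar\partial t$, and the latter form is a constant multiple of the Kähler–Einstein metric. Applying (C) to the map $w:\Omega\to\mathbb B^l$, we obtain $|\partial t|_\omega^2+|\Delta t|\le C$.

Fix a smooth function $\chi_0:\mathbb R\to[0,1]$ that vanishes on $(-\infty,1/2]$ and equals $1$ on $[1,\infty)$. Put $\chi=\chi_0(t+\log a_k)$. Then $|\partial\chi|_\omega^2+|\Delta\chi|\le C$ uniformly in $k$. The function $f=\chi^{2n}q$, extended by zero, is smooth on $\Omega$. As in (2.6),
$$\Delta\log f\ge\chi^{-2}\big(nf^{1/n}-C\big)\quad\text{where }f>0.$$
By Lemma 1.1, $f\le C$. Since $\chi=1$ when $w=w_k$, this proves the lower bound in (4.5).

For the upper bound, let $\gamma$ be an automorphism of $\mathbb B^l$ with $\gamma(0)=w_k$. Then
$$|\det\gamma'(0)|^2=(a_k/10)^{l+1},\qquad1-|\gamma(b)|^2\ge a_k/30\quad\text{for }|b|\le1/2.$$
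Given $\xi$ with $3/8\le|\xi|\le7/8$, define a holomorphic map from $\mathbb D^2\times\mathbb B^l$ to $\mathbb C^n$ by sending $(\alpha,\beta,b)$ to the point with
$$\xi_k=\xi+\alpha/8,\qquad\phi_k=\beta,\qquad w=\gamma(b/2).$$
On its image, $1/4<|\xi_k|<1$ and $|\eta_k|<2^{-k}$. So the image lies in $\Omega$ by (4.2).

This map sends the origin to $(r_k\xi,0,w_k)$. The squared modulus of its Jacobian at the origin equals $|J|^{-2}a_k^{l+1}$ times a constant depending only on $n$. Proposition 1.2 gives the upper bound in (4.5). $\square$

*Proof of Theorem 3.* Since $\Omega$ is a Reinhardt domain, $u(r_k\xi,0,w_k)$ depends only on $|\xi|$. Hence
$$U_k(\sigma)=u(r_ke^\sigma,0,w_k),\qquad\sigma<0,$$
is a smooth convex function. By (4.4), $U_k(\sigma)-2k\sigma-b_k$ is bounded on $I=[\log\frac38,\log\frac78]$, uniformly in $k$. By convexity, $|U_k'-2k|\le C$ on the middle third of $I$. By the mean value theorem there is a point $\sigma_k$ in this middle third with
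$$U_k'(\sigma_k)\ge2k-C,\qquad U_k''(\sigma_k)\le C.\tag{4.6}$$

Let $S_k=\{(r_k\xi,0,w_k):|\xi|\le e^{\sigma_k}\}$. Then
$$\int_{S_k}\omega=\pi\,U_k'(\sigma_k),$$
and the $\omega$-length of $bS_k$ is an absolute constant times $U_k''(\sigma_k)^{1/2}$. If $\omega=d\theta$ with $|\theta|_\omega$ bounded, Stokes' theorem and (4.6) give
$$\pi(2k-C)\le\int_{bS_k}\theta\le C'\quad\text{for every }k.$$
This is impossible. $\square$

## 5. Proof of Theorem 1

We assume only that $\Omega$ is bounded and pseudoconvex and satisfies the sector condition at each boundary point. Test functions are real and are extended by zero to $\mathbb C^n$. Let $D_\nu$ denote the real directional derivative along a vector $\nu$. Then
$$|D_\nu f|\le2\,|\nu|_\omega\,|\partial f|_\omega.\tag{5.1}$$

We first prove (0.1) with a compactly supported error term, and then remove that term.

**Lemma 5.1.** *There are a compact set $K\subset\Omega$ and a constant $C$ such that*
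$$\int_\Omega|f|\,dV\le C\int_\Omega|\partial f|_\omega\,dV+C\int_K|f|\,dV\tag{5.2}$$
*for all $f\in C_0^\infty(\Omega)$.*

*Proof.* Cover $b\Omega$ by finitely many balls $B_j$ centered at boundary points $p_j$. Let $\nu_j,r_j,s_j$ be the data of Definition 0.1 at $p_j$, with $s_j$ in the role of $s_0$. We take the radius of $B_j$ to be smaller than $\min\{r_j/2,\ s_j/2\}$. Let $m_j$ be the corresponding function of Corollary 2.3.

Let $\varphi\in C_0^\infty(\Omega\cap B_j)$. The diameter of $B_j$ is less than $s_j$, so for $x\in\operatorname{supp}\varphi$,
$$\varphi(x)=\int_0^{s_j}(D_{\nu_j}\varphi)(x-s\nu_j)\,ds.$$
Multiply by $e^{u(x)}$, integrate over $\operatorname{supp}\varphi$, and substitute $y=x-s\nu_j$. This gives
$$\int_\Omega|\varphi|\,dV\le\int_{\Omega\cap B_j}|D_{\nu_j}\varphi(y)|\,m_j(y)\,d\lambda(y).\tag{5.3}$$

Choose nonnegative functions $\chi_j\in C_0^\infty(B_j)$ with $\sum\chi_j\le1$ everywhere and $\sum\chi_j=1$ near $b\Omega$. Apply (5.3) to $\varphi=\chi_jf$. We estimate the term containing $D_{\nu_j}f$ by (5.1) and (2.7), and obtain
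$$\int_\Omega\chi_j|f|\,dV\le C\int_\Omega|\partial f|_\omega\,dV+\int_{\Omega\cap B_j}|f|\,|D_{\nu_j}\chi_j|\,m_je^{-u}\,dV.\tag{5.4}$$

The Euclidean derivatives $D_{\nu_j}\chi_j$ are bounded. By (0.7) and (2.8), the continuous function
$$E=\sum_j|D_{\nu_j}\chi_j|\,m_je^{-u}$$
is bounded on $\Omega$ and tends to zero at $b\Omega$. Choose a compact set $K\subset\Omega$ outside of which $E\le1/2$ and $\sum\chi_j=1$. Summing (5.4) over $j$, we get
$$\int_\Omega|f|\,dV\le C\int_\Omega|\partial f|_\omega\,dV+\frac12\int_\Omega|f|\,dV+C\int_K|f|\,dV.$$
Absorbing the middle term proves (5.2). $\square$

**Lemma 5.2.** *For every compact set $K\subset\Omega$ there is a constant $C_K$ such that*
$$\int_K|f|\,dV\le C_K\int_\Omega|\partial f|_\omega\,dV\quad\text{for all }f\in C_0^\infty(\Omega).$$

*Proof.* Fix a Euclidean unit vector $\nu$. Since $\Omega$ is bounded, integration along lines parallel to $\nu$ gives $\int|f|\,d\lambda\le C\int|D_\nu f|\,d\lambda$. By (5.1) and (1.2), $|D_\nu f|\le Ce^u|\partial f|_\omega$. Since $e^u$ is bounded on $K$, the lemma follows. $\square$

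*Proof of Theorem 1.* Lemmas 5.1 and 5.2 give (0.1). Following Cheeger [Ch], we apply (0.1) to $f^2$:
$$\int_\Omega f^2\,dV\le2C\int_\Omega|f|\,|\partial f|_\omega\,dV\le2C\Big(\int_\Omega f^2\,dV\Big)^{1/2}\Big(\int_\Omega|\partial f|_\omega^2\,dV\Big)^{1/2}.$$
Therefore $\lambda_0(\Omega)\ge(n+1)/C^2>0$. $\square$
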